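# The elliptic Stark conjecture for tetrahedral and octahedral forms

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove cases of the Elliptic Stark Conjecture in which the weight one forms are exotic. Let $g$ be a tetrahedral newform, or an octahedral one whose cubic resolvent field $F$ is totally real. For every large prime $p$ at which $g$ is regular, we show that the $p$-adic period attached to $g$ by Darmon and Rotger is an algebraic multiple of the logarithm of the Stark unit, as they conjectured. We deduce the Elliptic Stark Conjecture for $(E,g,g^*)$, up to an algebraic factor, for semistable curves $E$ of root number $-1$ and composite conductor, at large primes of split multiplicative reduction that are inert in $F$.

## 1. Introduction

A $p$-adic $L$-function is determined by its values in the range of interpolation, but it is at the other classical points that it is expected to detect units and algebraic cycles. The formulas of Leopoldt, Katz and Bertolini–Darmon–Prasanna are the standard examples. In each of them the geometry that produces the $p$-adic $L$-function also produces the units or the points.

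The Elliptic Stark Conjecture of Darmon, Lauder and Rotger [DLR] predicts such a formula when no geometry of this kind is available. Let $E/\mathbb Q$ be an elliptic curve and let $g,h$ be weight one forms with inverse characters. Suppose that $L(E,\rho_g\otimes\rho_h,s)$ has local signs $+1$ and a double zero at $s=1$. The conjecture asserts that, for suitable test vectors, the triple product $p$-adic $L$-function satisfies
$$\mathscr L_p^g(2,1,1)=\frac{\operatorname{Reg}(E,g_\alpha,h)}{\log_p(u_{g_\alpha})}.\tag{1.1}$$
The numerator is a $2\times2$ determinant of logarithms of global points, and $u_{g_\alpha}$ is a Stark unit for the adjoint of $g$. Gatti and Guitart [GG] extended the conjecture to higher weights.

The cases proved in [DLR], [CR] and [GG] concern theta series of an imaginary quadratic field. The Hida families then have complex multiplication, and $\mathscr L_p^g$ factors in terms of the functions of Katz and of Bertolini–Darmon–Prasanna. If $g$ is *exotic*, with projective image $A_4$, $S_4$ or $A_5$, there is no such factorisation, and to our knowledge the evidence for (1.1) has been numerical. (The variant in which $E$ is replaced by an Eisenstein series was proved for $h=g^*$ by Rivero and Rotger [RR].)

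Darmon and Rotger [DR2] isolated the part of (1.1) that depends only on $g$. They attached to $g_\alpha$ a $p$-adic period $\mathcal L_{g_\alpha}$ and conjectured that it is an algebraic multiple of $\log_p(u_{g_\alpha})$. This period occurs in the formula for $\mathscr L_p^g$ at every point $(k,1,1)$, whatever the rank.

In this article $g$ is tetrahedral, or octahedral with totally real cubic resolvent $F$. We prove two results, stated precisely in §2.3.

- **Theorem A** is the period conjecture of Darmon and Rotger for $g$, at all large regular primes.
- **Theorem B** is formula (1.1), up to $\overline{\mathbb Q}^\times$, for $h=g^*$ at large split multiplicative primes inert in $F$. One of the two points in the regulator is a Heegner point on a Shimura curve over $F$.

The adjoint of $g$ is induced from a quadratic character of $F$ of signature $(+,-,-)$. The Stark unit therefore defines a closed geodesic on a Shimura curve over $F$. This geodesic does not deform along the Hida family of $g$, so we reach it through congruences.

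In §3 we prove a version of Mazur's multiplicity one theorem for this Shimura curve, at suitable auxiliary primes $\ell\equiv1\pmod{p^n}$. In §4 we compare the geodesic with the product $g(z)g^*(\ell z)$ modulo the Eisenstein ideal. The periods over $F$ and over $\mathbb Q$ are matched by Faltings' isogeny theorem. In §5 we use diagonal classes and global duality to pass from the discrete logarithm of the unit modulo $\ell$ to its $p$-adic logarithm, and we let $n\to\infty$. Theorem B is proved in §6.

Several ideas come from earlier work. The congruence of §4 is the square of the identity predicted by Harris and Venkatesh [HV], at a special set of primes. For dihedral forms that identity is studied in [DHRV], [Le] and [Zh]. We take from [DHRV] the evaluation of the Shimura class on geodesics, and from [Le] the comparison of the formulas of Ichino and Waldspurger. The method of §3 is that of [CE] and [WWE]. Two reciprocity laws for one diagonal class are compared in [GGMR], and exceptional zeros are used as in §6 in [Ve], [DR3] and [BSV2].

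We do not treat icosahedral forms, octahedral forms with complex cubic resolvent, or small primes, and we do not bound the field of definition of the algebraic factors. Formula (1.1) remains open for exotic forms at primes of good reduction.

**Notations.** We fix embeddings of $\overline{\mathbb Q}$ in $\mathbb C$ and $\overline{\mathbb Q}_p$, and a compatible isomorphism $\overline{\mathbb Q}_p\simeq\mathbb C$. We write $A\doteq B$ if $A\in\overline{\mathbb Q}^\times B$. Frobenius elements are arithmetic. The symbol $\mathcal O$ denotes the integers of a large enough finite extension of $\mathbb Q_p$, depending only on $g$ and $p$. On $q$-expansions, $d=q\,\frac{d}{dq}$, $V_r$ is $q\mapsto q^r$, and $\phi^{[p]}$ is the $p$-depletion of $\phi$. The constant $p_0$ depends only on $g$ and will be enlarged finitely many times.

## 2. The conjectures for exotic forms

### 2.1. The Stark unit

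Let $g\in S_1(N,\chi_g)$ be a newform, $g^*$ its dual, and $\rho\colon G_{\mathbb Q}\to\operatorname{GL}(V)$ its Artin representation over $\overline{\mathbb Q}$. Let $W=\operatorname{End}^0(V)$, with the trace form, and let $H$ be the field cut out by $W$.

**Assumption 2.1.** The group $\operatorname{Gal}(H/\mathbb Q)$ is $A_4$ or $S_4$, and a cubic subfield $F\subset H$ is totally real.

The second condition is automatic for $A_4$. We have $W\simeq\operatorname{Ind}_F^{\mathbb Q}\chi$, where $\chi$ cuts out a quadratic extension $M/F$ in which exactly one real place $\infty_1$ splits. Let $u_M$ be a unit of $M$ of infinite order and of relative norm $1$. Let $w_1\in W$ span the line on which $G_F$ acts by $\chi$. For $\sigma\in\operatorname{Gal}(H/\mathbb Q)$ of order $3$, the element
$$u=\sum_{i=0}^2\sigma^i(u_M\otimes w_1)$$
spans $(\mathcal O_H^\times\otimes W)^{G_{\mathbb Q}}$.

Let $p>p_0$ be *regular*, meaning that $\rho(\operatorname{Frob}_p)$ has distinct eigenvalues $\alpha,\beta$. Choose eigenvectors $v_\alpha,v_\beta\in V$. Then $\operatorname{End}(V)$ has a basis consisting of the projectors $e_\alpha,e_\beta$ and the nilpotent maps $e^+\colon v_\alpha\mapsto v_\beta$ and $e^-\colon v_\beta\mapsto v_\alpha$. Put $e^0=e_\beta-e_\alpha$. We denote the coordinates of a $W$-valued object $y$ by $y^+,y^0,y^-$. The Stark unit of [DLR] is $u_{g_\alpha}=u^-$.

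### 2.2. Periods and diagonal classes

By [BeDi] a unique Hida family $\mathbf g$ passes through $g_\alpha$, and it is étale over weight space there. The derivative of its Galois representation with respect to the weight has a trace zero part $y_0\in H^1(\mathbb Q,W\otimes\mathcal O[1/p])$. Locally at $p$ we have $y_0^-=0$, and $y_0^0=\frac12\log_p\chi_{\rm cyc}$ on inertia.

The ordinary submodule and quotient of the Galois representation of $\mathbf g$ specialise to the lines $V^+=\langle v_\beta\rangle$ and $V^-=\langle v_\alpha\rangle$. Ohta's isomorphisms give functionals $\omega_{\mathbf g}$ and $\eta_{\mathbf g}$ on their Dieudonné modules [KLZ, §10.1]. We identify an unramified Artin representation with its Dieudonné module by means of $H\subset\overline{\mathbb Q}_p$. Following [DR2], define the non-zero numbers
$$\Omega_g=\omega_{\mathbf g}(v_\beta),\qquad \Xi_g=\eta_{\mathbf g}(v_\alpha),\qquad \mathcal L_{g_\alpha}=\Omega_g/\Xi_g .$$

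Let $h$ be one of the stabilisations $g^*_{1/\alpha}$, $g^*_{1/\beta}$, with period $\Omega_h$. Then $V\otimes V_h=\operatorname{End}(V)$ is the sum of the four lines $V^\pm\otimes V_h^\pm$, which we label $++,+-,-+,--$.

Let $\mathbf f$ be a Hida family of trivial tame character, and let $0\to\mathbf V^+\to\mathbf V\to\mathbf V^-\to0$ be the ordinary filtration of its self-dual Galois representation. For a choice of test vectors, write $\mathscr L_p^f(k)$ and $\mathscr L_p^g(k)$ for the values at $(k,1,1)$ of the two triple product $p$-adic $L$-functions of [DR1]. We normalise them by taking traces to the level of the dominant form. Thus
$$\mathscr L_p^g(2)=\lambda\big(\operatorname{Tr}(d^{-1}\breve f^{[p]}\cdot\breve h)\big),$$
where $\lambda$ is the coefficient of $g^*_{1/\beta}$ in the ordinary projection of a $p$-adic form of weight one and tame level $N$. This value is the same for both choices of $h$.

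**Theorem 2.2** ([BSV1, Theorem A]; see also [DR3]). *There is a class $\kappa\in H^1(\mathbb Q,\mathbf V\otimes\operatorname{End}V)$ such that, locally at $p$, the component $\kappa^{--}$ vanishes, the components $\kappa^{+-}$ and $\kappa^{-+}$ come from $\mathbf V^+$, and*
$$\mathscr L_p^f\doteq\Omega_g\Omega_h\langle\operatorname{Log}\kappa^{++},\eta_{\mathbf f}\rangle,\qquad \mathscr L_p^g\doteq\Xi_g\Omega_h\langle\operatorname{Log}\kappa^{-+},\omega_{\mathbf f}\rangle .$$
*Here $\operatorname{Log}$ is Perrin-Riou's map, applied in the first formula to the image of $\kappa^{++}$ in $\mathbf V^-$. In weight two, for an unramified character with Frobenius eigenvalue $\Psi$ and for its Tate twist, it equals respectively*
$$\frac{1-\Psi^{-1}}{1-\Psi/p}\exp^*\qquad\text{and}\qquad\frac{1-\Psi^{-1}/p}{1-\Psi}\log\quad(\Psi\ne1).$$

The class $\kappa$ is the push-forward of the diagonal class by the degeneracy maps that define the test vectors. The implied constants come from conventions on Atkin–Lehner operators and Gauss sums, and do not depend on the newforms in $\mathbf f$.

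### 2.3. Statement of the results

**Theorem A.** *Under Assumption 2.1, for every regular prime $p>p_0$ we have*
$$\mathcal L_{g_\alpha}\doteq\log_p(u_{g_\alpha}).$$

**Remark 2.3.** Theorem 2.2 holds for every regular exotic $g$ and arbitrary $h$ of weight one at which the eigencurve is étale. Theorem A therefore produces the denominator $\log_p(u_{g_\alpha})$ predicted in [DLR] and [GG] at all the points $(k,1,1)$. It also identifies the period in the rank zero formula of [GGMR].

Now let $E/\mathbb Q$ have conductor $N_E$ prime to $N$. We have
$$L(E,\operatorname{End}V,s)=L(E,s)\,L(E/F,\chi,s),$$
and the two factors have the same root number because $\det W=1$. Suppose that this root number is $-1$ and that the product has a zero of order exactly two at $s=1$. By the theorems of Gross–Zagier, Kolyvagin and Zhang (see [Ne]), the two Selmer groups are spanned by Heegner points $P\in E(\mathbb Q)$ and $Q\in(E(H)\otimes W)^{G_{\mathbb Q}}$.

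The regulator of [DLR] is the determinant of the logarithms of the values of the maps $e\mapsto\operatorname{tr}(e)P$ and $e\mapsto\operatorname{tr}(Qe)$ on $e_\beta$ and $e^+$. Hence
$$\operatorname{Reg}(E,g_\alpha,g^*)=\log_E(P)\log_E(Q^-).$$

**Theorem B.** *Let $g$ satisfy Assumption 2.1. Let $E$ be semistable, of composite conductor prime to $N$ and of root number $-1$, with $\operatorname{ord}_{s=1}L(E,\rho_g\otimes\rho_{g^*},s)=2$. Let $p>p_0$ be a prime of split multiplicative reduction for $E$ that is inert in $F$. Then, for Hsieh's test vectors,*
$$\mathscr L_p^g(2,1,1)\doteq\frac{\operatorname{Reg}(E,g_\alpha,g^*)}{\log_p(u_{g_\alpha})}.$$

Primes inert in $F$ are regular, since $\alpha/\beta$ then has order $3$.

## 3. Shimura curves and the Eisenstein ideal

In §§3–5 the regular prime $p>p_0$ is fixed, and $\ell\equiv1\pmod p$ is a varying prime that is inert in $F$. Put $n=\operatorname{ord}_p(\ell-1)$, and choose a surjection $\log_\ell\colon\mathbb F_\ell^\times\to\mathbb Z/p^n$. Let $\sigma_\ell$ be a Frobenius element at $\ell$. Let $\tau$ be the generator of the $p$-part of tame inertia that corresponds to $(e^{2\pi i/p^m})_m$, and let $\zeta\in\mathbb F_\ell^\times$ be its image under the tame character.

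### 3.1. The Hecke modules

Let $F'$ be $\mathbb Q$ or $F$, and put $\mathfrak l=\ell\mathcal O_{F'}$. Let $B/F'$ be the quaternion algebra that is split at all finite places and at exactly one real place, namely $\infty_1$ if $F'=F$. Let $X_{F'}$ be the complete Shimura curve uniformised by
$$B^\times\backslash(\mathbb C-\mathbb R)\times\widehat B^\times/\widehat F'^\times U_0(\mathfrak l).$$
Thus $X_{\mathbb Q}=X_0(\ell)$. Complex conjugation acts by $(z,b)\mapsto(\bar z,b)$ [MS].

Let $B'$ be the totally definite algebra of discriminant $\mathfrak l$. Let $\mathcal S$ be its set of ideal classes modulo the centre, and let $w_j$ be the order of the stabiliser of $j\in\mathcal S$. The $w_j$ are bounded independently of $\ell$. We pair divisors on $\mathcal S$ by $\langle i,j\rangle=w_j\delta_{ij}$. By the mass formula, $\mathbf e=\sum j/w_j$ has degree a fixed rational multiple of $N\mathfrak l-1$, so $\operatorname{ord}_p\deg\mathbf e=n$.

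Let $I$ be the ideal generated by $T_{\mathfrak q}-N\mathfrak q-1$ for $\mathfrak q\nmid p\ell$, and let $\mathfrak m=(p,I)$. Localise at $\mathfrak m$, and put
$$\mathbb M=\mathbb Z_p[\mathcal S]_{\mathfrak m},\qquad \mathbb H=H_1(X_{F'},\mathbb Z_p)_{\mathfrak m}=\mathbb H^+\oplus\mathbb H^-,$$
the decomposition being under complex conjugation. Let $\mathbb T$ be the Hecke algebra acting on $\mathbb M$, and $\mathbb T^0$ its cuspidal quotient. For $p>p_0$, no cusp form of level one and no non-trivial character of the narrow class group survives the localisation. So $\mathbb M[1/p]$ is free of rank one over $\mathbb T[1/p]=\mathbb T^0[1/p]\times\mathbb Q_p$, and $\mathbb H[1/p]$ is free of rank two over $\mathbb T^0[1/p]$.

The reduction of $X_{F'}$ at $\mathfrak l$ consists of two copies of the curve of level one. They cross at points indexed by $\mathcal S$, with thickness $w_j$ ([Ca], [Ja]). Let $\delta(j)$ be $w_j$ times the vanishing cycle at $j$, and let $\mathbb M^0$ be the degree zero part of $\mathbb M$. The Picard–Lefschetz formula gives an exact sequence and identities, up to universal signs,
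$$0\to\mathbb M/\mathbb Z_p\mathbf e\xrightarrow{\ \delta\ }\mathbb H\xrightarrow{\ \partial\ }\mathbb M^0\to0,\qquad \tau-1=\delta\partial,\qquad v\cdot\delta(s)=\langle\partial v,s\rangle.\tag{3.1}$$

The character $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\mapsto\log_\ell N(a/d)$ of $U_0(\mathfrak l)$, where $N$ is the norm to $\mathbb F_\ell$, defines an étale cover of $X_{F'}$. Its class is the *Shimura class* $\mathfrak S\colon\mathbb H\to\mathbb Z/p^n$. The cover is compatible with complex conjugation and with the Hecke correspondences prime to $\mathfrak l$. Hence $\mathfrak S$ kills $\mathbb H^-$ and $I\mathbb H$.

**Lemma 3.1.** *For both fields $F'$ we have $\mathfrak S(\delta(s))=\pm2\log_\ell(\zeta)\deg s$.*

*Proof.* Reduced norms in the arithmetic group are units, so $\log_\ell N(ad)=0$. It suffices to treat the character $a^2$. At a supersingular point, the cover of level $U_1(\mathfrak l)$ is obtained by adjoining a non-zero $\mathfrak l$-torsion point $t$ of the universal formal module of height two. In a suitable coordinate the deck group acts on $t$ by Teichmüller representatives, and $t^{N\mathfrak l-1}$ is a parameter of one branch at the node. So the vanishing cycle acts through the tautological map $\widehat{\mathbb Z}(1)\to\mu_{N\mathfrak l-1}$. The norm carries this to the tautological map to $\mu_{\ell-1}$. ∎

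### 3.2. The choice of auxiliary primes

Fix an imaginary quadratic field $K$ of discriminant prime to $N$. Let $\widetilde H$ be the compositum of $K$ and the field cut out by $\rho$. Fix $\sigma_*\in\operatorname{Gal}(\widetilde H/\mathbb Q)$ that is non-trivial on $K$ and has order $3$ on $H$. The vector $\nu=2\rho(\sigma_*)-\operatorname{tr}\rho(\sigma_*)$ spans the line of $W$ fixed by $\sigma_*$.

If $\sigma_\ell$ maps to $\sigma_*$, put $R_\ell(u)=\log_\ell\operatorname{tr}(u\nu)$. The vector $\nu$ is a multiple of $w_1+\sigma_*w_1+\sigma_*^2w_1$. Therefore $R_\ell(u)$ is a fixed multiple of $\log_\ell$ of the norm from $\mathbb F_{\ell^3}$ of the reduction of $u_M$.

Let $b_1,b_2$ be the Kummer cocycles modulo $p$ of a basis $\varepsilon_1,\varepsilon_2$ of $\mathcal O_F^\times/\pm1$. By Tate's theorem and the finiteness of $K_2(\mathcal O_{F'})$, for $p>p_0$ we have
$$H^2(\mathcal O_{F'}[1/p],\mathbb F_p(2))=0.\tag{3.2}$$
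So there is a cochain $\mu$, unramified outside $p$, with $d\mu=b_1\cup b_2$. The units of $F$ are $p$-th powers at $\mathfrak l$, because their norms are $\pm1$ and the norm $\mathbb F_{\ell^3}^\times\to\mathbb F_\ell^\times$ is bijective on $p$-parts. Thus $\mu$ restricts to an unramified homomorphism at $\mathfrak l$.

**Definition 3.2.** Let $y_1$ be a multiple of $y_0$ whose class is integral and not divisible. The prime $\ell$ is *good* if $\sigma_\ell$ maps to $\sigma_*$ and:

1. $\log_\ell2$, $\log_\ell p$, $R_\ell(u)$ and $\operatorname{tr}(\nu\,y_1(\sigma_\ell))$ are units;
2. $\mu(\sigma_\ell^3)\neq0$.

**Lemma 3.3.** *There are good primes with $n$ arbitrarily large.*

*Proof.* Let $L=\widetilde H(\mu_{p^m})$, and choose $\sigma\in G_{\mathbb Q}$ that maps to $\sigma_*$ and is trivial on $\mu_{p^m}$. The four classes in (1) have values in the reductions of $\mathbb Z_p(1)$, $W(1)$ and $W$. These modules are irreducible and have no invariants under a normal subgroup of $\operatorname{Gal}(L/\mathbb Q)$ of order prime to $p$. Hence the classes restrict non-trivially to $G_L$. Each condition in (1) fails for $\sigma\gamma$, with $\gamma\in G_L$, on at most one coset of a subgroup of index at least $p$. As $p>4$, we may assume that $\sigma$ satisfies (1).

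Replacing $\sigma$ by $\sigma[\gamma_1,\gamma_2]$ with $\gamma_i\in G_L$ preserves (1). It changes $\mu(\sigma^3)$, up to sign, by the Kummer pairing of $\gamma_1\wedge\gamma_2$ with
$$\sum_{i=0}^2\sigma^i\varepsilon_1\wedge\sigma^i\varepsilon_2\in{\textstyle\bigwedge^2}\mathcal O_H^\times .$$
Evaluating this element on the logarithms at two conjugate places gives $\pm3$ times the regulator of $F$. So it is non-zero modulo $p$ for $p>p_0$, and (2) can be arranged. We conclude by Chebotarev's theorem. ∎

### 3.3. Multiplicity one

From now on $\ell$ is good. For $F'=\mathbb Q$ the next result is due to Mazur [Ma1].

**Proposition 3.4.** *We have $\mathbb T^0/I=\mathbb Z/p^n$. If $s\in\mathbb M$ has unit degree, then $\mathbb M$ is free over $\mathbb T$ with basis $s$, and $\mathbb H^\pm$ is free over $\mathbb T^0$ with basis $\delta(s)^\pm$.*

*Proof.* Write the Galois action on $\mathbb H[1/p]$ as $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ in a basis where complex conjugation is $\operatorname{diag}(-1,1)$. Extend it by $\operatorname{diag}(\chi_{\rm cyc},1)$ on the Eisenstein factor of $\mathbb T[1/p]$. Then $a$ and $d$ take values in $\mathbb T$, and $a\equiv\chi_{\rm cyc}$, $d\equiv1$ modulo $I$.

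Let $\mathcal B$ and $\mathcal C$ be the modules spanned by the values of $b$ and $c$. We have $c(\sigma)b(\sigma')=d(\sigma\sigma')-d(\sigma)d(\sigma')$ and $ad-bc=\chi_{\rm cyc}$. Hence $I$ is generated by the values of $d-1$ and contains $\mathcal{BC}$. The lattices $\mathbb T\oplus\mathcal C$ and $\mathcal B\oplus\mathbb T$ are Galois stable. Their finite quotients are finite flat at $p$, unramified outside $p\ell$, and killed by $(\tau-1)^2$.

*Step 1: $c(\tau)$ generates $\mathcal C$.* A non-zero map $\mathcal C\to\mathbb F_p$ gives a non-split extension of $\mathbb F_p(1)$ by $\mathbb F_p$. The connected–étale sequence splits it above $p$. If it were unramified at $\mathfrak l$, it would contradict (3.2) by Poitou–Tate duality. So the map is non-zero on $c(\tau)$. We write $\bar c$ for the resulting cocycle with values in $\mathbb F_p(-1)$.

*Step 2: $\mathcal{BC}\subset\mathfrak mI$.* Suppose that $\theta\colon I/\mathfrak mI\to\mathbb F_p$ is non-zero on $\mathcal{BC}$. Then $\mathcal B\oplus\mathbb T$ has a three-dimensional quotient $\mathcal E$ on which Galois acts by
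$$\begin{pmatrix}1&\bar c&\theta(d-1)\\0&\chi_{\rm cyc}&\bar b\\0&0&1\end{pmatrix},$$
where $\bar b$ is a non-trivial class. The relation $(\tau-1)^2=0$ gives $\bar b(\tau)=0$. By flatness, $\bar b$ is the Kummer class of a non-trivial unit. This is impossible if $F'=\mathbb Q$.

If $F'=F$, complete $\bar b$ to a basis $\bar b,b'$ of $\mathcal O_F^\times/p$. Let $\mathcal E'$ be the quotient of $\mathcal E$ by its first line. By (3.2), $b'$ lifts to a class in $H^1(\mathcal O_F[1/p],\mathcal E'(1))$. The new coordinate of the lift can be taken to be a non-zero multiple of $\mu$ plus a quadratic polynomial in $b_1,b_2$. Let $z\in H^2(F,\mathbb F_p(1))$ be the obstruction to lifting this class to $\mathcal E(1)$.

Above $p$, the extension $\mathcal E$ of $\mathcal E'$ is pulled back from its étale quotient. So $z$ is there the cup product of an unramified character with a unit, and it vanishes. It also vanishes away from $p\ell$. At $\mathfrak l$ both $\bar b$ and $b'$ are trivial, so $z$ is a non-zero multiple of $\bar c\cup\mu$. This is non-zero, since $\bar c$ is ramified and $\mu$ is unramified and non-trivial. We have contradicted the reciprocity law.

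*Step 3: $I$ is principal.* By Step 2, each $\theta(d-1)$ is a homomorphism. It is unramified above $p$ by flatness. If it vanishes at $\tau$ it is unramified everywhere, hence zero for $p>p_0$, and then $\theta=0$. So $x=d(\tau)-1$ generates $I$. Write $\mathbb T=\mathbb Z_p[X]/(X\Phi(X))$ and $\mathbb T^0=\mathbb Z_p[X]/(\Phi)$, with $\Phi$ distinguished.

The module $\mathcal C$ is free over $\mathbb T^0$ on $c(\tau)$. Modulo $I$, the tame relation gives $N\mathfrak l^{-1}c(\tau)=N\mathfrak l\,c(\tau)$. Hence $\operatorname{ord}_p\Phi(0)\le n$.

*Step 4: freeness.* The vector $\Phi(x)s$ is Eisenstein, so comparing degrees gives
$$\Phi(x)s=\frac{\Phi(0)\deg s}{\deg\mathbf e}\,\mathbf e .$$
Since $\mathbf e$ is primitive, $\operatorname{ord}_p\Phi(0)=n$ and $\Phi(x)s\notin p\mathbb M$. The element $\Phi(x)$ spans the unique minimal ideal of $\mathbb T/p$. So $t\mapsto ts$ is injective modulo $p$, and it is bijective because the ranks agree.

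Now $\mathbb M^0=x\mathbb M$. By (3.1), $(\tau-1)/x$ maps $\mathbb H$ onto $\mathbb T^0\delta(s)$. Its diagonal entries are $-1$ and $1$, so $\mathbb T^0\delta(s)^\pm=\mathbb H^\pm$. ∎

From now on, symbols without a subscript refer to $F'=\mathbb Q$. We use the following further facts from [Ma1, Chapter II]. The algebra $\mathbb T$ contains all the Hecke operators. The module $S_2(\Gamma_0(\ell),\mathbb Z_p)_{\mathfrak m}$ is free of rank one over $\mathbb T^0$. Since $\log_\ell2$ is a unit, we may take $x=T_2-3$ as generator of $I$.

Let $E_2=\frac{\ell-1}{24}+q+\cdots$ be the Eisenstein series of level $\ell$, and let $U=\Delta(\ell z)/\Delta(z)$. The cover $\sqrt[p^n]{U}$ is étale over $X_0(\ell)$ and defines a class $\mathfrak R\colon\mathbb H\to\mu_{p^n}$. It is Eisenstein, and it is given by the periods of $d\log U=24E_2\,dq/q$. The valuation of $U$ changes by $12$ across each supersingular annulus, so
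$$\mathfrak R(\delta(s))=\zeta^{\pm12\deg s}.\tag{3.3}$$
Hence $(\mathfrak S,\mathfrak R)$ identifies $\mathbb H/x\mathbb H$ with $\mathbb Z/p^n\oplus\mu_{p^n}$.

## 4. A congruence for the triple product

Let $G\in S_2(\Gamma_0(\ell))$ be the trace of $g(z)g^*(\ell z)$. The Shimura class has an image in $H^1(X_0(\ell)_{\mathbb Z/p^n},\mathcal O_X)$, so Serre duality gives $\langle G,\mathfrak S\rangle\in\mathcal O/p^n$. The aim of this section is the following.

**Proposition 4.1.** *There is $C\in\overline{\mathbb Q}^\times$ such that $\langle G,\mathfrak S\rangle^2=C\,R_\ell(u)^2$ for all good $\ell$.*

Let $f$ run over the newforms of $\mathbb T^0$. A subscript $f$ denotes the $f$-component, and $(f,f)$ is the Petersson norm. All $L$-functions are evaluated at $s=1$. We write $A\sim B$ if $A/B$ is a non-zero complex number that depends neither on $f$ nor on $\ell$.

By cubic base change (Langlands; Jacquet–Piatetski-Shapiro–Shalika), $f$ lifts to a Hilbert newform $f_F$ of level $\mathfrak l$. This gives a homomorphism $\mathbb T^0_F\to\mathbb T^0$ that preserves the Eisenstein ideals.

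### 4.1. Toric cycles

The prime $\ell$ is inert in $K$. So the class groups of $K$ and $FK$, modulo those of the base fields, give divisors $s\in\mathbb M$ and $s_F\in\mathbb M_F$. Their degrees do not depend on $\ell$ and are prime to $p$.

The prime $\mathfrak l$ splits in $M$, so $\mathcal O_M$ embeds in an Eichler order of level $\mathfrak l$ in $B$. The adelic quotient of the torus $M^\times/F^\times$ maps to a finite union of closed geodesics on $X_F$. We orient it by the identity component at $\infty_1$ and obtain $Z\in\mathbb H_F$. Complex conjugation acts on the torus by a translation, so $Z\in\mathbb H_F^+$. The fundamental group of each circle is commensurable with $u_M^{\mathbb Z}$, independently of $\ell$. By the definition of $\mathfrak S$, we get that $\mathfrak S(Z)$ is a fixed non-zero multiple of $\pm R_\ell(u)$.

Let $w=\{0,\infty\}$ be the winding element of $X_0(\ell)$. Then $xw=\{1/2,0\}\in\mathbb H^+$, and $\mathfrak S(xw)=\pm2\log_\ell2$ is a unit.

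Let $*$ be the complex structure on the real homology of either curve. The explicit Waldspurger formula [CST, Theorem 1.8], together with the Mellin transform for $w$, gives
$$\langle s_f,s_f\rangle\sim\frac{L(f)L(f,\chi_K)}{(f,f)},\qquad w_f\cdot*w_f\sim\frac{L(f)^2}{(f,f)},\tag{4.1}$$
$$\langle s_{F,f},s_{F,f}\rangle\sim\frac{L(f_F)L(f_F,\chi_K)}{(f_F,f_F)},\qquad Z_f\cdot*Z_f\sim\frac{L(f_F)L(f_F,\chi)}{(f_F,f_F)}.\tag{4.2}$$
No local factor at $\ell$ occurs, because the level is prime to the discriminants. By Proposition 3.4, $s$ and $s_F$ are generators. Hence $L(f)$, $L(f,\chi_K)$, $L(f_F)$ and $L(f_F,\chi_K)$ are non-zero.

**Lemma 4.2.** *There is $t\in\mathbb T^0$, with all $t_f$ algebraic, such that*
$$\frac{L(f_F,\chi)}{L(f_F,\chi_K)}\sim t_f^2\,x_f^2\,\frac{L(f)}{L(f,\chi_K)},\qquad t\,\mathfrak S(xw)\equiv\pm\frac{\deg s}{\deg s_F}\,\mathfrak S(Z)\pmod I.$$

*Proof.* By Proposition 3.4, write $Z=t_1\delta(s_F)^+$ and $xw=t_2\delta(s)^+$, where $t_2$ is a unit. Let $t$ be the image of $t_1$ in $\mathbb T^0$, divided by $t_2$. The congruence follows from Lemma 3.1.

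The $f$-components of $\mathbb H_F$ and $\mathbb H$ are isomorphic two-dimensional representations of $G_F$. An isomorphism $\varphi$ respects the images of $\tau-1$, so we may scale it so that $\varphi(\delta(s_F)_f)=\delta(s)_f$. It commutes with complex conjugation, hence $\varphi(Z_f)=t_fx_fw_f$.

By Faltings' theorem, $\varphi$ is a linear combination of homomorphisms of Jacobians. It therefore commutes with $*$. Both intersection forms are alternating, so $\varphi$ multiplies them by one scalar $D$. Choose $v$ with $(\tau-1)v=\delta(s_F)_f$. Applying (3.1) to $v$ and to $\varphi(v)$ gives $\langle s_f,s_f\rangle=D\langle s_{F,f},s_{F,f}\rangle$. Consequently
$$\frac{Z_f\cdot*Z_f}{\langle s_{F,f},s_{F,f}\rangle}=t_f^2x_f^2\,\frac{w_f\cdot*w_f}{\langle s_f,s_f\rangle},$$
and we conclude by (4.1) and (4.2).

Finally, a multiple of $\varphi$ is a combination of homomorphisms with algebraic coefficients. Such a combination is algebraic both on Betti homology and on the cocharacter groups of the toric parts at $\ell$. So $t_f$ is algebraic. ∎

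**Lemma 4.3.** *There is $t'\in\mathbb T^0\otimes\mathcal O$, with all $t'_f$ algebraic, such that $L(f_F,\chi_K)\sim t'_f\,L(f,\chi_K)^3$. Modulo $I$, the element $t'$ is a non-zero algebraic number independent of $\ell$.*

*Proof.* For an odd Dirichlet character $\psi$, let $\Lambda_\psi\in\mathbb H^-\otimes\mathcal O$ be Birch's cycle, whose $f$-period is $\sim L(f,\psi)$. Its image under $\mathfrak R$ is the corresponding value for $E_2$. This is a fixed non-zero multiple of $(1-\psi(\ell))B_{1,\psi}B_{1,\bar\psi}$ [Ma2]. Since $\chi_K(\ell)=-1$, the cycle $\Lambda_{\chi_K}$ generates $\mathbb H^-\otimes\mathcal O$.

If $F$ is cyclic, then $L(f_F,\chi_K)=L(f,\chi_K)L(f,\psi)L(f,\bar\psi)$, where $\psi$ is $\chi_K$ times a cubic character.

Otherwise $L(f_F,\chi_K)=L(f,\chi_K)L(f/K_2,\psi)$, where $K_2$ is the real quadratic resolvent of $F$. Here $\psi$ is $\chi_K$ times a cubic ring class character, and it is totally odd. The prime $\ell$ splits in $K_2$. In this case let $\Lambda_\psi\in\mathbb H^-\otimes\mathcal O$ be the $\psi$-weighted sum of the closed geodesics of $K_2$. By [CST, Theorem 1.8], the product of the $f$-periods of $\Lambda_\psi$ and $\Lambda_{\bar\psi}$ is $\sim L(f/K_2,\psi)$. By the formula of Hecke and Meyer, $\mathfrak R(\Lambda_\psi)$ is a fixed non-zero multiple of $(1-\psi(\mathfrak l_2))L(\psi,0)$, for a prime $\mathfrak l_2\mid\ell$ of $K_2$. Here $L(\psi,0)\neq0$.

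In both cases the value of $\psi$ at $\ell$ or $\mathfrak l_2$ is a primitive sixth root of unity. We take $t'=(\Lambda_\psi/\Lambda_{\chi_K})(\Lambda_{\bar\psi}/\Lambda_{\chi_K})$. ∎

### 4.2. The triple product

Let $\lambda_f$ be the coefficient of $f$ in $G$.

**Lemma 4.4.** *There are polynomials $P_r\in\overline{\mathbb Q}[X]$ for the primes $r\mid N$, with $P_r(r+1)\ne0$, such that*
$$\lambda_f^2\sim\prod_{r\mid N}P_r(a_r(f))\cdot\frac{L(f)L(f_F,\chi)}{(f,f)^2}.$$

*Proof.* The involution $w_\ell$ exchanges $g(z)g^*(\ell z)$ and $g^*(z)g(\ell z)$, up to a root of unity determined by $\sigma_*$. So $\lambda_f^2\sim|\lambda_f|^2$, and we may use Ichino's formula [Ic]. The archimedean factor is constant. When one of the three local representations is a principal series, the local integral is the square of the absolute value of a Rankin–Selberg integral [MV, Lemma 3.4.2].

At $\ell$ we apply this to $g^*$. Modulo the spherical vector, its test vector is a multiple of the section supported on the Iwahori cell, and the normalised local integral unfolds to $1/(\ell+1)$. This factor cancels against the volume of $X_0(\ell)$ and the relation $(f,f)\sim\ell L(\operatorname{Ad}f)$.

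At $r\mid N$ we apply it to $f$, writing $a_r(f)=r^{z}+r^{1-z}$. Let $Y(z)$ be the Rankin–Selberg integral of the new Whittaker vector of $g$, its conjugate, and the characteristic function of $\mathbb Z_r^2$, divided by $L_r(z,g\times g^*)$. Then $Y\in\overline{\mathbb Q}[r^{\pm z}]$, and the local factor is $\sim Y(z)Y(1-z)$. This is a polynomial in $a_r(f)$. The value $Y(1)$ is a non-zero multiple of the norm of the Whittaker vector. The local functional equation then gives $Y(0)\ne0$. ∎

**Lemma 4.5.** *For $\phi\in M_2(\Gamma_0(\ell),\mathbb Z_p)$ we have $\langle x\phi,\mathfrak S\rangle=\pm a_0(\phi)\,\mathfrak S(xw)$.*

*Proof.* Lift $\mathfrak S$ to $\widetilde{\mathfrak S}\in H^1_c(Y_0(\ell),\mathbb Z/p^n)$. The class $x\widetilde{\mathfrak S}$ vanishes on closed cycles and takes the value $\mathfrak S(xw)$ on $w$. So it is $\pm\mathfrak S(xw)$ times the boundary class of the cusp $\infty$. The map to $H^1(X_0(\ell)_{\mathbb Z/p^n},\mathcal O_X(-\text{cusps}))$ is Hecke equivariant. The image of the boundary class pairs with $\phi$ by its residue at $\infty$. ∎

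*Proof of Proposition 4.1.* By [Gr, Proposition 5.6], the series $\Theta=\frac12(\deg s)^2+\sum_m\langle T_ms,s\rangle q^m$ lies in $M_2(\Gamma_0(\ell),\mathbb Z_p)$. The coefficient of $f$ in it is $\langle s_f,s_f\rangle$. By Lemma 4.5, $\langle x\Theta,\mathfrak S\rangle$ is a unit. So $x\Theta$ generates the cusp forms at $\mathfrak m$, and $G_{\mathfrak m}=t_G\,x\Theta$ with $t_G\in\mathbb T^0\otimes\mathcal O$.

Lemma 4.4 and (4.1) give
$$t_{G,f}^2\sim\prod_rP_r(a_r(f))\cdot\frac{L(f_F,\chi)}{x_f^2L(f)L(f,\chi_K)^2}.$$
By Lemmas 4.2 and 4.3, it follows that
$$t_G^2=C'\prod_rP_r(T_r)\cdot t^2t'$$
for a constant $C'$ independent of $\ell$. The constant is algebraic, since all the other terms are algebraic and non-zero at each $f$. Now multiply by $\langle x\Theta,\mathfrak S\rangle^2$, reduce modulo $I$, and use the congruences of Lemmas 4.2, 4.3 and 4.5. ∎

## 5. The proof of the period formula

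In this section the constants implied by $\doteq$ are independent of $f$ and $\ell$, up to sign. We write $A\approx B$ if $A\equiv\pm CB\pmod{p^{n-c}}$, where $C\in\overline{\mathbb Q}^\times$ and $c$ are independent of $\ell$. We write $W$ also for its self-dual $\mathcal O$-lattice. Let $J=J_0(\ell)$, and let $\mathsf a\in\mathbb T$ be the unit root of $X^2-T_pX+p$. Thus $\mathsf a\equiv1\pmod I$.

### 5.1. A diagonal class at the Eisenstein ideal

Take $h=g^*_{1/\beta}$. The lines $++,+-,-+,--$ are then spanned by $e^+,e_\beta,e_\alpha,e^-$. For $\phi\in M_2(\Gamma_0(\ell),\mathbb Z_p)$ put
$$\mathcal I(\phi)=\lambda\big(\operatorname{Tr}(d^{-1}\phi^{[p]}\cdot V_\ell h)\big).$$
This functional is bounded independently of $\ell$.

We apply Theorem 2.2 to the Hida family of $f$, with test vectors $f(z)$, $g(z)$, $g^*(\ell z)$, and specialise in weight two. Then $\mathscr L_p^g(2)=\mathcal I(f)$. By [DR1, Theorem 4.7],
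$$\mathscr L_p^f(2)=\frac{\lambda_f}{\mathcal E_0(f)\mathcal E_1(f)}\prod_\gamma(1-\gamma/\mathsf a_f),\qquad\gamma\in\{1,1,\alpha/\beta,\beta/\alpha\}.$$
The denominator $\mathcal E_0(f)\mathcal E_1(f)$ also occurs in the specialisation of $\eta_{\mathbf f}$ to level $\ell$ [KLZ, Proposition 10.1.1], and it cancels.

The trace of $\kappa$ lies in the Selmer group of $f$. This group vanishes by Kolyvagin–Logachev, since $L(f)\ne0$. So $\kappa$ has values in $W$, and Theorem 2.2 becomes
$$\Omega_g\Omega_h\exp^*\kappa^+\doteq r_1(\mathsf a_f)(1-\mathsf a_f^{-1})^2\lambda_ff,\qquad \Xi_g\Omega_h\langle\log\kappa^0,f\rangle\doteq r_2(\mathsf a_f)(1-\mathsf a_f^{-1})\,\mathcal I(f).$$
Here $r_1,r_2\in\overline{\mathbb Q}(X)$ are fixed rational functions with no zero or pole in the residue disc of $1$.

Rescale each $\kappa$ and sum over $f$. We obtain $\xi\in H^1(\mathbb Q,\mathbb H\otimes W)[1/p]$ such that, locally at $p$, $\xi^-=0$, the class $\xi^0$ is finite, and
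$$\exp^*\xi^+=G_{\mathfrak m},\qquad\langle\log\xi^0,(1-\mathsf a^{-1})\phi\rangle\doteq\mathcal L_{g_\alpha}\,\mathcal I(r(\mathsf a)\phi).\tag{5.1}$$
The second identity holds for all cusp forms $\phi$ at $\mathfrak m$, with $r(\mathsf a)\in1+I\otimes\mathcal O$.

**Lemma 5.1.** *The class $\xi$ lies in $H^1(\mathbb Q,\mathbb H\otimes W)$.*

*Proof.* The singular part of $\xi$ at $p$ lies in the $e^+$-component. It pairs with the $e^-$-component of the local points. Since $\alpha/\beta\not\equiv1$, those points lie in the formal group, so the singular part is integral by (5.1). If $\xi$ were not integral, it would give a non-zero element of the $W$-part of the $\mathfrak m^\infty$-Selmer group of $J$ over $H$. The $W$-part of the Selmer group of the isogeny $x$ would then be non-zero.

An element of the latter group is a pair $(y,z)\in H^1(\mathbb Q,W/p^n)\oplus H^1(\mathbb Q,W(1)/p^n)$. Away from $\ell$, the class $y$ is unramified and $z$ is a unit. At $\ell$, local points come from the torus of the Tate uniformisation. So by Lemma 3.1 and (3.3) the localisations of $y$ and $z$ determine each other.

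The ramification of $y$ at $\ell$ is a multiple of $\nu$. Pairing $y$ with $u$ shows that this multiple is killed by the unit $R_\ell(u)$. Hence $y$ is everywhere unramified, and $y=0$ because $p$ does not divide the class number of $H$. Then $z$ is trivial at $\ell$. It is thus a multiple of $u$, and it is zero because $R_\ell(u)$ is a unit. ∎

### 5.2. Iterated integrals of Eisenstein series

The functional $\mathcal I$ turns out to vanish on $E_2$, so we need its first order deformation. Put $D_\ell=\operatorname{tr}(\nu\,y_0(\sigma_\ell))$. Its valuation does not depend on the good prime $\ell$.

**Lemma 5.2.** *We have $\mathcal I(E_2)=0$. There is $E_2'\in M_2(\Gamma_0(\ell),\mathbb Z_p)_{\mathfrak m}$ such that, modulo $p^n$,*
$$IE_2'\subset\mathbb Z_pE_2,\qquad(1-\mathsf a^{-1})E_2'\equiv-\log_\ell(p)E_2,$$
*and $\mathcal I(E_2')\approx\log_\ell(p)\,D_\ell$.*

*Proof.* Let $A$ be a $p$-adic form of weight zero. We have $U_p(V_pA\cdot V_\ell h)=A\cdot V_\ell U_ph$, and $\lambda$ has the same $U_p$-eigenvalue as $h$. So the functional
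$$\mathcal J(A)=\lambda(\operatorname{Tr}(A\cdot V_\ell h))$$
satisfies $\mathcal J\circ V_p=\mathcal J$.

Put $\mathcal G=\sum_{p\nmid a}a^{-1}q^{ab}$, summed over $a,b\ge1$. Then $A_0=\mathcal G-V_\ell\mathcal G$ is a $p$-adic form of weight zero, and $d^{-1}E_2^{[p]}=(1-V_p)A_0$. This proves that $\mathcal I(E_2)=0$.

Let $\psi=1+\epsilon\log_\ell$, a character with values in the dual numbers over $\mathbb Z/p^n$. Consider the series with non-constant parts
$$\sum\psi(b)\,b\,q^{ab},\qquad\sum\psi(a)\,b\,q^{ab},\qquad\sum_{p\nmid a}\psi(b)a^{-1}q^{ab},\qquad\sum_{p\nmid a}\psi(a)a^{-1}q^{ab}.$$
The first two are classical forms of weight two and character $\psi$. The last two are $p$-adic forms $A_1,A_2$ of weight zero and character $\psi$. Indeed, they are obtained from Siegel units $\mathsf u$ of level $\ell$ by applying $d\log$ and $\frac1p\log(\mathsf u^p/\mathrm{Frob}\,\mathsf u)$.

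At $\epsilon=0$ the first two reduce to $E_2$. The last two reduce to $A_0$, up to a constant that is a multiple of $\frac1p\log_p\ell$. So the difference of the first two is $\epsilon E_2'$, and $A_1-A_2\equiv\epsilon A'\pmod{p^{n-1}}$, where $E_2'$ and $A'$ have trivial character. The form $E_2'$ is the higher Eisenstein series of Merel and Lecouturier; see [DHRV]. For primes $r\ne\ell$ we find
$$(T_r-r-1)E_2'=(r-1)\log_\ell(r)E_2,$$
which gives the two congruences.

Applying $d^{-1}$ to the depletions of the first two series gives $(1-\psi(p)V_p)A_1$ and $(1-V_p)A_2$. Hence
$$d^{-1}E_2'^{[p]}\equiv(1-V_p)A'-\log_\ell(p)V_pA_0,$$
and $\mathcal I(E_2')\approx\log_\ell(p)\,\mathcal J(A_0)$.

It remains to compute $\mathcal J(A_0)$. Let $\mathbf E_k$ be the ordinary Eisenstein family of level one, normalised by $\mathbf E_0=1$. Its derivative at $k=0$ is a fixed non-zero rational multiple of $\mathcal G$. Let $\mathbf h$ be the Hida family of $h$, which is a twist of $\mathbf g$, and put $\phi_k=\mathbf h_{1+k}/\mathbf E_k$. These are forms of weight one, and
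$$\operatorname{Tr}\big(V_\ell\phi_k\cdot V_\ell\mathbf E_k/\mathbf E_k\big)=\ell^{-k}a_\ell(\mathbf g_{1+k})\,\phi_k .$$
Differentiate at $k=0$ and apply $\lambda$. The terms containing the derivative of $\phi_k$ cancel, because $\lambda$ is Hecke equivariant. So $\mathcal J(A_0)$ is a fixed multiple of the derivative of $\ell^{-k}a_\ell(\mathbf g_{1+k})$. That derivative is $\frac12D_\ell$ modulo $\log_p\ell$. ∎

The lemma shows that $\mathsf a-1$ generates $I$, and that (5.1) also holds for $\phi=E_2$. We may therefore take $\phi=E_2'$ in (5.1). For any cusp form $\widetilde E\equiv E_2\pmod{p^n}$ at $\mathfrak m$, this gives
$$\langle\log\xi^0,\widetilde E\rangle\approx\mathcal L_{g_\alpha}D_\ell .\tag{5.2}$$

### 5.3. Proof of Theorem A

Put $y=\mathfrak S_*\xi\in H^1(\mathbb Q,W/p^n)$ and $z=\mathfrak R_*\xi\in H^1(\mathbb Q,W(1)/p^n)$. We apply the reciprocity law to the pairs $(y,u)$ and $(y_0,z)$. All these classes are unramified outside $p\ell$, so only $\ell$ and $p$ contribute.

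*The prime $\ell$.* The image of $\xi$ in $H^1(\mathbb Q_\ell,\mathbb M^0\otimes W)$ is unramified, because the module is torsion free with Frobenius of finite order. So on inertia $\xi$ takes values in the vanishing cycles. By Lemma 3.1 and (3.3), there is $m\in\mathcal O/p^n$ such that $y$ restricts to $\pm2m\nu\log_\ell$ on inertia and $\operatorname{ord}_\ell z=\pm12m\nu$. Therefore
$$\langle y,u\rangle_\ell\approx m\,R_\ell(u),\qquad\langle y_0,z\rangle_\ell\approx m\,D_\ell .$$

*The prime $p$.* The $\mathfrak m$-part of the formal group of $J$ is a formal torus. The dual of $\mathfrak S$ is a map $\mu_{p^n}\to J$, which is a cocharacter of this torus modulo $p^n$. Its differential is the coherent Shimura class. Likewise $\mathfrak R$ is a character of the torus modulo $p^n$, with differential $d\log U$.

We have $y^-=0$. The class $y^0$ is unramified, hence orthogonal to units. So $\langle y,u\rangle_p$ is the pairing of $\xi^+$ with the image of $u^-$ under the cocharacter. This image is the Kummer class of a point of the formal group whose logarithm is $\log_p(u^-)\,\mathfrak S$ modulo $p^n$. By the definition of $\exp^*$ and (5.1),
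$$\langle y,u\rangle_p\approx\langle G,\mathfrak S\rangle\log_p(u^-).$$

We also have $y_0^-=0$ and $z^-=0$, and $z^0$ is a unit. Hence $\langle y_0,z\rangle_p\approx\log_p(z^0)$. Since $\mathsf a-1$ generates $I$, the group $J(\mathbb F_p)_{\mathfrak m}$ has order $p^n$ and is generated by the cuspidal point. So $\xi^0$ is the sum of a multiple of that point and a point of the formal group. The cuspidal point is rational, so it contributes a power of $\ell$ to $z^0$, and $\log_p\ell\equiv0\pmod{p^n}$. The other summand contributes the pairing of its logarithm with $d\log U$. With (5.2) we obtain
$$\langle y_0,z\rangle_p\approx\langle\log\xi^0,\widetilde E\rangle\approx\mathcal L_{g_\alpha}D_\ell .$$

*Conclusion.* The valuation of $D_\ell$ is constant, so the second pair gives $m\approx\mathcal L_{g_\alpha}$. The first pair then gives
$$\mathcal L_{g_\alpha}R_\ell(u)\approx\langle G,\mathfrak S\rangle\log_p(u^-).$$
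Square this, use Proposition 4.1, and divide by the unit $R_\ell(u)^2$. We get $\mathcal L_{g_\alpha}^2\approx\log_p(u^-)^2$. By Lemma 3.3 we can let $n\to\infty$, and Theorem A follows. ∎

## 6. The proof of a special case of the Elliptic Stark Conjecture

We place ourselves in the setting of Theorem B. Let $\mathbf f$ be the Hida family of $E$, and $a_p(k)$ its $U_p$-eigenvalue. For $k>2$ with $k\equiv2\pmod{2(p-1)}$, let $f_k$ be the corresponding newform. Let $q_E$ be the Tate period and $\log_q$ the branch of the logarithm that kills it. We regard $\log_q$ as a function on $E$, and write $\log_E=c_E\log_q$, where $\omega_E=c_E\,dt/t$.

Call a function *admissible* if it is analytic near $k=2$ and its value at $2$ lies in $\overline{\mathbb Q}^\times$.

### 6.1. The second derivative of $\mathscr L_p^f$

We use the following theorem of Bertolini–Darmon [BD, Theorem 5.4] and Mok [Mo]. It requires a second prime of multiplicative reduction, which is why $N_E$ is assumed composite.

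**Theorem 6.1.** *Let $F'$ be $\mathbb Q$ or $F$, let $\mathfrak p=p\mathcal O_{F'}$, and let $\psi$ be a character of $F'$ with $\psi^2=1$ and conductor prime to $N_E$. There is a function $L_p(\psi,k)$, analytic near $k=2$, whose value at $k>2$ is*
$$\Big(1-\psi(\mathfrak p)\big(p^{k/2-1}/a_p(k)\big)^{[F':\mathbb Q]}\Big)^2L(f_k/F',\psi,k/2)$$
*times an admissible function and a period depending only on $k$, $F'$ and the signature of $\psi$. Moreover:*

1. *If $\psi(\mathfrak p)=-1$, then $L_p(\psi,2)$ is algebraic, and it is non-zero if $L(E/F',\psi,1)\neq0$.*
2. *If $\psi(\mathfrak p)=1$ and $L(E/F',\psi,s)$ has a simple zero at $1$, then $L_p(\psi,k)$ has a double zero at $2$. Its leading coefficient is $\doteq\log_q(\operatorname{Tr}_{F'_{\mathfrak p}/\mathbb Q_p}P_\psi)^2$, where $P_\psi$ is the Heegner point.*

For $\psi=\chi$ we have $\chi(\mathfrak p)=1$, and the trace in (2) is $\doteq Q^0$. It is the sum of three linearly independent global points, so $\log_q(Q^0)\neq0$.

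**Proposition 6.2.** *The function $\mathscr L_p^f(k)$ attached to $(\mathbf f,g,g^*)$ has a double zero at $k=2$, with leading coefficient $\doteq\log_q(P)\log_q(Q^0)$.*

*Proof.* By [Hs, Theorem A], for $k>2$ the function $A=\mathscr L_p^f$ satisfies
$$A(k)^2=b(k)\,\Pi(k)\prod_\gamma\big(1-\gamma\,p^{k/2-1}/a_p(k)\big)^2\,L(f_k\otimes\varrho,k/2).\tag{6.1}$$
Here $\varrho=1\oplus\operatorname{Ind}\chi$, the $\gamma$ are the eigenvalues of $\varrho(\operatorname{Frob}_p)$, the function $b$ is admissible, and $\Pi(k)$ depends only on $f_k$. To compare $\Pi$ with the periods of Theorem 6.1, we construct a second function $A'$ that satisfies (6.1) and does not vanish at $2$.

By [FH] there is a quadratic character $\chi'$ of $F$ with $L(E/F,\chi',1)\ne0$ and $\chi'(\mathfrak p)=-1$ that agrees with $\chi$ at infinity and above $N_E/p$. Indeed, these local conditions force the sign $+1$. The character $\chi_0=\det\operatorname{Ind}\chi'$ is even, takes the value $-1$ at $p$, and takes the value $1$ at the other primes dividing $N_E$. By [FH] again, there is a real quadratic field $K'$, split at the primes dividing $N_E$, with $L(E,\chi_0\chi_{K'},1)\ne0$.

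The representation $\chi_0\otimes\operatorname{Ind}\chi'$ is odd, with image $A_4$ or $S_4$ in $\operatorname{SO}_3$. By the theorems of Tate and Langlands–Tunnell, it is the adjoint of a weight one newform $g'$ of level prime to $N_E$. The Asai representation of the base change $g'_{K'}$, twisted by $\chi_0\chi_{g'}^{-1}$, is
$$\varrho'=\chi_0\chi_{K'}\oplus\operatorname{Ind}\chi' .$$

Let $A'$ be the twisted triple product $p$-adic $L$-function, constructed as in [BF]. Explicitly, take a test vector for $g'_{K'}$, deplete it at one prime above $p$, and apply the $(k/2-1)$-th power of the corresponding theta operator. Restrict the result to the diagonal, twist by $\chi_0\chi_{g'}^{-1}$, and take the coefficient of $\mathbf f_k$ in the ordinary projection of its trace.

We compute $A'(k)^2$ by Ichino's formula, which covers the algebra $K'\times\mathbb Q$. Since $p$ and $\infty$ split in $K'$, the local integrals there are those of [Hs]. At every other place one factor is a principal series, so by Prasad's theorem the test vector can be chosen to make the local integral non-zero at $k=2$. At the primes dividing $N_E/p$ the local component of $f_k$ is a fixed twist of the Steinberg representation, so the integral does not depend on $k$. At the remaining primes $r$, Macdonald's formula shows that it is a rational function of $a_r(f_k)r^{(1-k)/2}$, with algebraic coefficients and regular at tempered parameters. It is therefore admissible.

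Hence $A'$ satisfies (6.1) with $\varrho'$ in place of $\varrho$. At $k=2$ the form that we restrict is classical, so $A'(2)$ is algebraic. It is non-zero, because $L(E,\varrho',1)\ne0$ and $\varrho'(\operatorname{Frob}_p)$ does not have the eigenvalue $1$.

The characters $1$ and $\chi_0\chi_{K'}$ have the same signature, and so do $\chi$ and $\chi'$. Comparing interpolation formulas, all periods and Euler factors cancel in the ratio of
$$A(k)^2\,L_p(\chi_0\chi_{K'},k)\,L_p(\chi',k)\qquad\text{and}\qquad A'(k)^2\,L_p(1,k)\,L_p(\chi,k).$$
So the ratio is admissible, and the proposition follows from Theorem 6.1. ∎

### 6.2. A local computation

At $k=2$ the filtration of $\mathbf V$ is Tate's extension $0\to\mathbb Q_p(1)\to V_pE\to\mathbb Q_p\to0$, whose class is $q_E$. The derivative of the character of $\mathbf V^-$ is $\pm\frac12\log_q$, by Greenberg and Stevens. Normalise $\operatorname{Log}$ on $\mathbf V^-$ by the basis $1$ of $\mathbb Q_p$. The derivative formula for the Coleman map at an exceptional zero [Ve, §3] states that, for $v\in H^1(\mathbb Q_p,\mathbf V^-)$,
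$$\operatorname{Log}(v)=C(k-2)\,\frac{v_2(q_E)}{\operatorname{ord}_p(q_E)}+O\big((k-2)^2\big),\qquad C\in\mathbb Q^\times.\tag{6.2}$$
Here $v_2\in\operatorname{Hom}(\mathbb Q_p^\times,\mathbb Q_p)$ is the specialisation of $v$. The next lemma is also due to Venerucci; we include the argument.

**Lemma 6.3.** *If $z\in H^1(\mathbb Q_p,\mathbf V)$ specialises to the Kummer class of a local point $R$, then*
$$\langle\operatorname{Log}z,\eta_{\mathbf f}\rangle=C'(k-2)^2c_E^{-1}\log_q(R)+O\big((k-2)^3\big),\qquad C'\in\overline{\mathbb Q}^\times.$$

*Proof.* Represent $z$ as $\widetilde R+(k-2)z_1$, where $\widetilde R$ is a cochain in $\mathbf V^+$ that lifts a Kummer cocycle of $R$. The image $v$ of $z_1$ in $\mathbf V^-$ is a cocycle, and $\operatorname{Log}z=(k-2)\operatorname{Log}v$. To first order, the equation $dz=0$ reads $q_E\cup v_2=\pm\frac12\log_q\cup R$ in $H^2(\mathbb Q_p,\mathbb Q_p(1))$. That is, $v_2(q_E)=\pm\frac12\log_q(R)$. Now apply (6.2). The basis $1$ corresponds to $dt/t$, on which $\eta_f$ takes a value $\doteq c_E^{-1}$. ∎

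### 6.3. Proof of Theorem B

Apply Theorem 2.2 with $h=g^*_{1/\alpha}$. The lines $++,+-,-+,--$ are now spanned by $e_\beta,e^+,e^-,e_\alpha$. Write the weight two specialisation of $\kappa$ as $\kappa_1\cdot\mathrm{id}+\kappa_W$. The $e_\alpha$-component vanishes at $p$, so locally
$$\kappa_1=\kappa_W^0=\tfrac12\kappa^{++}.$$

The global class $\kappa_1\in H^1(\mathbb Q,V_pE)$ is orthogonal to $P$ at $p$, by the reciprocity law. It is therefore finite at $p$, and so is $\kappa_W^0$. The components $\kappa_W^\pm$ come from $\mathbb Q_p(1)$, so they are finite as well. Thus $\kappa_W$ is a Selmer class, and $\kappa_W=cQ$ for some $p$-adic scalar $c$.

The first formula of Theorem 2.2, Lemma 6.3 and Proposition 6.2 give
$$\Omega_g\Omega_h\,c\,c_E^{-1}\log_q(Q^0)\doteq\log_q(P)\log_q(Q^0).$$
Since $\log_q(Q^0)\ne0$, we get $\Omega_g\Omega_h\,c\doteq\log_E(P)$.

In the second formula of Theorem 2.2, the eigenvalue $\Psi$ is a primitive cube root of unity. The Euler factor is therefore algebraic and non-zero, and
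$$\mathscr L_p^g(2)\doteq\Xi_g\Omega_h\,c\,\log_E(Q^-)\doteq\frac{\log_E(P)\log_E(Q^-)}{\mathcal L_{g_\alpha}}.$$
Theorem A replaces $\mathcal L_{g_\alpha}$ by $\log_p(u_{g_\alpha})$. ∎

**Remark 6.4.** The proof also shows that the generalised Kato class of $(E,g_\alpha,g^*_{1/\alpha})$ is non-zero and satisfies
$$\Omega_g\Omega_h\,\kappa\doteq\log_E(Q^0)\,P+\log_E(P)\,Q,$$
which is the shape predicted in [DR2].
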